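\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ot}{\tilde{\omega}_t}
\newcommand{\oh}{\hat{\omega}}
\newcommand{\osf}{\omega_{SF}}
\newcommand{\owp}{\omega_{\rm WP}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The Rate of Collapsing of Fibred Calabi-Yau Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate at which Ricci--flat K\"ahler metrics on a fibred
Calabi-Yau manifold collapse to the canonical metric on the base. If the
K\"ahler class of the fibers is scaled by $t$, then away from the singular
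fibers the error is exactly of order $t$, in every $C^r$ norm. No assumption is
made on the smooth or singular fibers, and the manifold need not be projective.
For fibrations defined by a semiample line bundle on a projective manifold we
also identify the coefficient of $t$. As an application, we show that the
metrics on a hyperk\"ahler manifold with a Lagrangian fibration are
exponentially close to an explicit semi-flat metric. This extends an estimate
of Gross-Wilson for $K3$ surfaces to all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Calabi-Yau $n$-manifold, that is, a compact connected K\"ahler
manifold with $c_1(M)=0$ in $H^2(M,\mathbb{R})$. Every K\"ahler class on $M$
contains exactly one Ricci--flat metric \cite{Ya}. When $M$ is fibred over a
space of lower dimension and the class tends to the pullback of a K\"ahler
class from the base, these metrics collapse. The limit is by now well
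understood, but the speed of convergence has been known only in the few cases
where the metrics can be constructed by gluing or perturbation. The purpose of
this paper is to find it in general.

We work in the setting of Gross-Tosatti-Zhang \cite{GTZ}. Let $\omega_M$ be a
Ricci--flat K\"ahler metric on $M$ and let $f:M\to Z$ be a holomorphic map to a
compact K\"ahler manifold $(Z,\omega_Z)$. Suppose that $N=f(M)$ is normal of
dimension $m$, with $0<m<n$, and that $f$ has connected fibers. Put $k=n-m$,
$\omega_N=\omega_Z|_N$ and $\omega_0=f^*\omega_Z$. Let $D\subset N$ be the
analytic set formed by the singular points of $N$ and the critical values of
$f:M\to N$, and write $N_0=N\backslash D$, $M_0=f^{-1}(N_0)$ and
$M_y=f^{-1}(y)$. We scale $\omega_M$ and $\omega_Z$ so that
$\int_{M_y}\omega_M^k=\int_N\omega_N^m=1$ for $y\in N_0$, and we write
$dd^c=\sqrt{-1}\partial\overline{\partial}$. For $0<t\leq 1$, the Ricci--flat
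metric $\ot=\omega_0+t\omega_M+dd^c\vp_t$, with $\sup_M\vp_t=0$, solves
\begin{equation}\label{ma}
\ot^n=\binom{n}{m}c_t\,t^k\mu,\qquad \mu=\frac{\omega_M^n}{\int_M\omega_M^n}.
\end{equation}
Here $c_t\geq 1$ is a polynomial in $t$, and
\[
c_t=1+at+O(t^2),\qquad
a=\frac{m}{k+1}\int_M\omega_0^{m-1}\wedge\omega_M^{k+1}>0.
\]

We recall what is known about these metrics. By \cite{DP,EGZ} and
\cite[Lemma 3.1]{To1}, on $M$ we have
\begin{equation}\label{global}
|\vp_t|\leq C,\qquad \ot\geq C^{-1}\omega_0,
\end{equation}
and the diameter of $\ot$ is uniformly bounded \cite{To,Zh}. Tosatti \cite{To1}
proved that on each compact set $K\subset M_0$
\begin{equation}\label{c2}
C_K^{-1}(\omega_0+t\omega_M)\leq\ot\leq C_K(\omega_0+t\omega_M),
\end{equation}
and that $\vp_t\to f^*\vp$, where $\omega=\omega_N+dd^c\vp$ is a K\"ahler metric
on $N_0$ with $\omega^m=f_*\mu$. The Ricci form of $\omega$ is the
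Weil-Petersson form $\owp\geq0$. Gross-Tosatti-Zhang \cite{GTZ} showed that
\begin{equation}\label{smooth}
\vp_t\to f^*\vp\quad\text{in }C^\infty_{\rm loc}(M_0)
\end{equation}
when $M$ is projective and the smooth fibers are tori. After further progress,
including \cite{HT1,TWY}, Hein-Tosatti \cite[Theorem A]{HT} proved
\eqref{smooth} for every $f$ as above, and obtained an asymptotic expansion of
$\ot$.

These results give no rate for $\ot-f^*\omega$. The expansion of \cite{HT}
contains a term pulled back from the base, which is shown to tend to zero by a
compactness argument. The same term is left over in the estimate of
Datar-Jacob-Zhang \cite[Appendix A]{DJZ} for torus fibers. That its rate of
decay is unknown is pointed out after Theorem B in \cite{HT}, and again, for
torus fibers, in the survey \cite[\S 3.3]{To2}. The question is global on the
base, so the singular fibers cannot be avoided. Rates were previously available
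when there are no singular fibers \cite{Fi}, for elliptic $K3$ surfaces
\cite{GW,CVZ}, and for certain threefolds with Lefschetz $K3$ fibrations
\cite{Li1}.

To state our first result we fix a semi-flat form. For
$\phi\in C^\infty(M_0)$ define a function on $N_0$ by
\[
E(\phi)(y)=\frac{1}{k+1}\sum_{j=0}^k\int_{M_y}\phi\,
(\omega_M+dd^c\phi)^j\wedge\omega_M^{k-j}.
\]
With $\beta=\frac{1}{k+1}f_*(\omega_M^{k+1})\geq0$, we have
\begin{equation}\label{energy}
\tfrac{1}{k+1}f_*\big((\omega_M+dd^c\phi)^{k+1}\big)=\beta+dd^cE(\phi).
\end{equation}
Let $\xi\in C^\infty(M_0)$ be the function with $E(\xi)=0$ such that
$\omega_{SF,y}=(\omega_M+dd^c\xi)|_{M_y}$ is a Ricci--flat K\"ahler metric for
all $y\in N_0$, and set
\[
\osf=\omega_M+dd^c\xi-f^*\beta,\qquad \mu_y=\omega_{SF,y}^k.
\]
By \eqref{energy} we have $f_*(\osf^{k+1})=0$, which is the normalization used
in \cite{BCS}. There are unique functions $v_t$ on $N_0$ and $u_t$ on $M_0$ with
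\begin{equation}\label{psi}
\psi_t:=\vp_t-f^*\vp=f^*v_t+t\xi+tu_t,\qquad \int_{M_y}u_t\,d\mu_y=0.
\end{equation}
Setting $\gamma_t=\beta+t^{-1}dd^cv_t$, we obtain the identity
\begin{equation}\label{decomp}
\ot=f^*(\omega+t\gamma_t)+t(\osf+dd^cu_t).
\end{equation}

\begin{theorem}\label{main1}
As $t\to0$, the forms $\gamma_t$ remain bounded in $C^\infty_{\rm loc}(N_0)$ and
the functions $u_t/t$ remain bounded in $C^\infty_{\rm loc}(M_0)$. Moreover
$\tr_\omega\gamma_t\to a$ in $C^\infty_{\rm loc}(N_0)$. In particular, for every
nonempty compact set $K\subset M_0$ and every $r\geq0$ there is a constant $C$
such that
\begin{equation}\label{rate}
C^{-1}t\leq\|\ot-f^*\omega\|_{C^r(K,\omega_M)}\leq Ct
\end{equation}
for all small $t>0$, and
$\|t^{-1}\ot|_{M_y}-\omega_{SF,y}\|_{C^r(M_y)}\leq Ct$ for $y\in f(K)$.
\end{theorem}

Thus the base term in \cite{HT,DJZ} is $O(t)$. Since $a>0$, the order $t$ is
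attained in the base directions as well as along the fibers. As far as we know,
no upper bound by a positive power of $t$ was available in \eqref{rate}, even
for the abelian fibrations of \cite{GTZ}.

Our second result identifies the coefficient of $t$. It uses the following
property:
\begin{itemize}
\item[(H)] The identity of $N_0$ extends to a homeomorphism from the metric
completion of $(N_0,\omega)$ onto $N$.
\end{itemize}
This property does not involve $\omega_M$. Extending work of Song-Tian-Zhang
\cite{STZ}, Sz\'ekelyhidi \cite{Sz} proved that (H) holds whenever $M$ is
projective and $f$ is the fibration defined by a semiample line bundle whose
first Chern class is proportional to $[\omega_0]$.

\begin{theorem}\label{main2}
If {\rm (H)} holds, then in $C^\infty_{\rm loc}(M_0)$
\[
\ot=f^*\omega+t(\osf+f^*\gamma)+o(t).
\]
Here $\gamma=\beta+dd^cw$ satisfies $\tr_\omega\gamma=a$, and
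$w\in C^\infty(N_0)$ is determined up to a constant by the condition that
\begin{equation}\label{weak}
\int_{N_0}w\,(\tr_\omega dd^ch)\,\omega^m
=\int_{N_0}h\,(a-\tr_\omega\beta)\,\omega^m
\end{equation}
for all $h\in C^0(N)\cap C^\infty(N_0)$ such that $\tr_\omega dd^ch$ has compact
support in $N_0$.
\end{theorem}

In the case relevant to the mirror symmetry picture of \cite{GW,GTZ}, the
expansion stops at the linear term.

\begin{theorem}\label{main3}
Suppose that $M$ is an irreducible hyperk\"ahler manifold and $f$ is a
Lagrangian fibration, or that $m=1$ and the smooth fibers are tori. Then for
every compact set $K\subset M_0$ there is $\delta>0$ such that, for all $r\geq0$
and all small $t>0$,
\[
\Big\|\ot-\Big(1+\frac{at}{m}\Big)f^*\omega-t\osf\Big\|_{C^r(K,\omega_M)}
\leq C_{K,r}\,e^{-\delta/\sqrt t}.
\]
\end{theorem}

For elliptic $K3$ surfaces with $24$ nodal fibers, an exponential estimate of
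this kind is due to Gross-Wilson \cite{GW}. In higher dimensions it is the
behaviour suggested by the work of Gaiotto-Moore-Neitzke \cite{GMN}. The error in
\cite{DJZ} is $O(t^p)$ for all $p$, modulo the undetermined base term.

The main step in the proof of Theorem \ref{main1} is to show that $v_t$, after a
modification near $D$, is subharmonic up to an error of total mass $O(t)$. The
fiberwise identity of Braun-Choi-Schumacher \cite{BCS} bounds the error by
$t\,(\tr_\omega\owp)\sup_{M_y}u_t$. We prove that $\sup_{M_y}u_t$ grows at most
logarithmically near $D$. For this we extend to bases of any dimension the
uniform Skoda inequality proved for one-parameter degenerations by Li
\cite{Li2} and Cao \cite{Ca}. The logarithm matters only within distance
$t^\ve$ of $D$, and there the mass of $\owp$ is $O(1/|\log t|)$. The two
logarithms cancel, and this gives the sharp rate. The smooth convergence
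\eqref{smooth} is then used to pass from an integral estimate to $C^r$
estimates.

In Section \ref{sect1} we fix notation and deduce Theorem \ref{main3} from
Theorem \ref{main1}. Section \ref{sect2} contains the estimates near the singular
fibers that do not involve $t$. We prove Theorem \ref{main1} in Section
\ref{sect3} and Theorem \ref{main2} in Section \ref{sect4}.

\section{Torus fibers and hyperk\"ahler manifolds}\label{sect1}

We begin with some notation, which applies to arbitrary fibers. We identify real
$(1,1)$-forms with Hermitian forms, and often omit $f^*$. On $N_0$ we use the
probability measure $\nu=\omega^m$, and we write $\Delta=\tr_\omega dd^c$ and
$|\nabla h|^2=\tr_\omega(dh\wedge d^ch)$. The corresponding Laplacian of
$\omega_{SF,y}$ is $\Delta_y$. The ratio of $\mu$ to $f^*\omega^m\wedge\osf^k$ is
constant on each fiber by Ricci--flatness, and both measures push forward to
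$\nu$, so
\begin{equation}\label{fubini}
\mu=f^*\omega^m\wedge\osf^k.
\end{equation}

Split $TM_0$ into the vertical bundle and its $\osf$-orthogonal complement,
which is isomorphic to $f^*TN_0$. The blocks of a Hermitian form are denoted by
subscripts $hh,hv,vh,vv$. If $X^h$ is the horizontal lift of
$X\in T^{1,0}_yN_0$, then by \cite[\S\S 3--4]{BCS}
\begin{equation}\label{bcs}
\Delta_y\big(\osf(X^h,\overline{X^h})\big)=\owp(X,\overline X)-|A_X|^2,
\end{equation}
where $A_X$ is the harmonic representative of the Kodaira-Spencer class of $X$.
The normalization $f_*(\osf^{k+1})=0$ says that $(\osf)_{hh}$ has average zero on
each fiber. Thus $b=\tr_\omega(\osf)_{hh}$ and $W=\tr_\omega\owp$ satisfy
\begin{equation}\label{beq}
\int_{M_y}b\,d\mu_y=0,\qquad \Delta_yb=W-\kappa,\qquad \kappa\geq0,\qquad
\int_{M_y}\kappa\,d\mu_y=W.
\end{equation}

Let $G_t=\omega_{SF,y}+dd^cu_t|_{M_y}=t^{-1}\ot|_{M_y}$ and
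$\rho_t=G_t^k/\mu_y$, so that $\int_{M_y}\rho_t\,d\mu_y=1$. Let $H_t$ be the
quotient metric that $\ot$ induces on $f^*TN_0$. It is the Schur complement of
the vertical block, so $H_t\leq(\ot)_{hh}$ and
\begin{equation}\label{schur}
H_t=\omega+t\gamma_t+t\big[(\osf+dd^cu_t)_{hh}
-(dd^cu_t)_{hv}\,G_t^{-1}\,(dd^cu_t)_{vh}\big].
\end{equation}
By \eqref{fubini}, equation \eqref{ma} takes the form
\begin{equation}\label{det}
\rho_t\,{\det}_\omega H_t=c_t.
\end{equation}
Since $c_t\geq1$, the arithmetic-geometric mean inequality gives
\begin{equation}\label{amgm}
\tr_\omega H_t\geq m\rho_t^{-1/m}.
\end{equation}

For the rest of this section we assume Theorem \ref{main1}.

\begin{proposition}\label{expo}
If the smooth fibers are tori, then for every compact set $K\subset M_0$ there
is $\delta>0$ such that $\|u_t\|_{C^r(K)}\leq C_{K,r}e^{-\delta/\sqrt t}$ for all
$r$.
\end{proposition}

\begin{proof}
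Harmonic tensors on a flat torus are parallel. So the right hand side of
\eqref{bcs} is constant on $M_y$, and hence zero. It follows that
$(\osf)_{hh}=0$ and $\osf^{k+1}=0$.

We work over a coordinate ball $B_1\Subset N_0$. For small $t$, both $\ot$ and
$\omega_t^\sharp=f^*(\omega+t\gamma_t)+t\osf$ are uniformly equivalent to
$\omega_0+t\omega_M$ there. Put
$\Theta=\sum_{j=0}^{n-1}\ot^j\wedge(\omega_t^\sharp)^{n-1-j}$. By \eqref{fubini},
\[
t\,dd^cu_t\wedge\Theta=\ot^n-(\omega_t^\sharp)^n
\]
is the product of $\mu$ and a function on $B_1$. Since $u_t$ has average zero on
the fibers, $\int\zeta^2u_t\,dd^cu_t\wedge\Theta=0$ for every
$\zeta\in C_c^\infty(B_1)$. Integration by parts and Cauchy-Schwarz give
\[
\int\zeta^2du_t\wedge d^cu_t\wedge\Theta
\leq4\int u_t^2\,d\zeta\wedge d^c\zeta\wedge\Theta.
\]
The vertical metric is of size $t$, so the Poincar\'e inequality on the fibers
yields
\[
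\int\zeta^2u_t^2\,d\mu\leq Ct\int u_t^2\,|\nabla\zeta|^2\,d\mu.
\]
Hence, if $A$ is a large constant, the integral of $u_t^2$ over $f^{-1}(B_s)$
drops by at least half when $s$ decreases by $A\sqrt t$. Iterating, we get
$\|u_t\|_{L^2(f^{-1}(B_{1/2}))}\leq Ce^{-2\delta/\sqrt t}$ for some $\delta>0$.
We conclude by interpolating with the $C^\infty_{\rm loc}$ bounds for $u_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
In both cases the smooth fibers are tori. We write $\approx$ for equality up to
$O(e^{-\delta/\sqrt t})$ in every $C^r$ norm over a given compact set. By
Proposition \ref{expo}, \eqref{schur} and \eqref{det},
\begin{equation}\label{approx}
G_t\approx\omega_{SF,y},\qquad H_t\approx\omega+t\gamma_t,\qquad
{\det}_\omega H_t\approx c_t.
\end{equation}
In view of \eqref{decomp}, it suffices to show that
$H_t\approx(1+at/m)\omega$. If $m=1$ this is clear, since then $c_t=1+at$.

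In the hyperk\"ahler case $k=m$, and we refer to \cite[Part III]{GHJ} for the
standard facts used below. The holomorphic symplectic form $\Omega$ is parallel
for $\ot$, which has holonomy $Sp(m)$. So the map $TM\to T^*M$ defined by
$\Omega$ is a constant multiple of an isometry. As the fibers are Lagrangian, it
takes the vertical bundle onto $f^*T^*N_0$, on which the induced metric is dual
to $H_t$. Therefore $H_t=s_t\Phi(G_t)$, where $s_t>0$ is a constant and $\Phi(G)$
is the metric on $f^*TN_0$ dual to $G$ under $\Omega$. The map $\Phi$ does not
depend on $t$. Letting $t\to0$, we see that $s_t\to s_0>0$ and
$s_0\Phi(\omega_{SF,y})=\omega$. Now \eqref{approx} gives
$H_t\approx(s_t/s_0)\omega$ and $(s_t/s_0)^m\approx c_t$.

Finally, $\int_M(\omega_0+t\omega_M)^{2m}$ is a constant multiple of the $m$-th
power of the Beauville-Bogomolov form of $[\omega_0+t\omega_M]$, and
$[\omega_0]$ is isotropic. So $c_t$ is the $m$-th power of a linear function of
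$t$, which forces $c_t=(1+at/m)^m$.
\end{proof}

\section{Semi-flat forms near the singular fibers}\label{sect2}

In this section we bound the potentials on $M_y$, and the mass of $\owp$, as $y$
approaches $D$. Constants $C$ are independent of $y$.

Let $\pi:\hat N\to N$ be a resolution which is an isomorphism over $N_0$, such
that $\hat N$ is K\"ahler and $\pi^{-1}(D)=\bigcup_iE_i$ is a divisor with simple
normal crossings. Fix a K\"ahler form $\oh\geq\pi^*\omega_N$. Choose defining
sections $\sigma_i$ of $E_i$ and Hermitian metrics with
$\ell_i:=-\log|\sigma_i|^2\geq1$, and put
\[
L=1+\sum_i\ell_i.
\]
This is a proper function on $N_0$, and $-C\oh\leq dd^c\ell_i\leq C\oh$ there.
Let $J=\omega_0^m\wedge\omega_M^k/\omega_M^n$. We claim that
\begin{equation}\label{poly}
J\geq e^{-CL},\qquad \omega\geq e^{-CL}\oh,\qquad
\nu(\{L\geq T\})\leq Ce^{-T/C}.
\end{equation}
Indeed, if $g_j$ are local generators of the ideal of $D$, the Nullstellensatz on
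$\hat N$ gives $e^{-CL}\leq\sum|g_j|^2\leq Ce^{-L/C}$. The functions $J$ and
$\pi^*\omega_N^m/\oh^m$ are locally comparable to sums of squared moduli of
holomorphic functions whose common zeros lie over $D$. The Nullstellensatz then
gives the first two bounds, since $\omega\geq C^{-1}\omega_N$ by \eqref{global}.
The third holds because $\nu=f_*\mu$ and a small negative power of
$\sum|g_j\circ f|^2$ is locally integrable on $M$.

By \eqref{fubini}, $\mu_y$ is proportional to $J^{-1}\omega_M^k$ on $M_y$, so
\begin{equation}\label{dens}
e^{-CL(y)}\omega_M^k\leq\mu_y\leq e^{CL(y)}\omega_M^k.
\end{equation}

We will twice use the following form of the truncation method for elliptic
equations with $L^1$ data (cf.\ \cite{BG}). For $s\in\mathbb{R}$ and $\lambda>0$,
let $\tau_{s,\lambda}g=\min((g-s)_+,\lambda)$.

\begin{lemma}\label{trunc}
Let $g$ be a continuous function on a Euclidean ball $U$. Suppose that
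$\tau_{s,\lambda}g\in W^{1,2}(U)$ and
$\int_U|\nabla\tau_{s,\lambda}g|^2\leq\Lambda\lambda$ for all $s,\lambda$. If
$s_0$ is a median of $g$, then $\|g-s_0\|_{L^1(U)}\leq C_U\Lambda$.
\end{lemma}

\begin{proof}
The function $\tau_{s_0,\lambda}g$ vanishes on at least half of $U$. For some
$p>2$ the Sobolev-Poincar\'e inequality therefore gives
$\lambda^2|\{g\geq s_0+\lambda\}|^{2/p}\leq C\Lambda\lambda$. The same argument
applies to $\lambda-\tau_{s_0-\lambda,\lambda}g$. Hence
$|\{|g-s_0|\geq\lambda\}|\leq C\min(1,(\Lambda/\lambda)^{p/2})$, and we integrate
in $\lambda$.
\end{proof}

We first prove two rough estimates on the fibers.

\begin{lemma}\label{rough}
Let $y\in N_0$. If $g$ is a Lipschitz function on $M_y$ and
$\bar g=\int_{M_y}g\,\omega_M^k$, then
\begin{equation}\label{poinc}
\int_{M_y}|g-\bar g|\,\omega_M^k\leq e^{CL(y)}\int_{M_y}|dg|_{\omega_M}\,\omega_M^k.
\end{equation}
If $u\in C^\infty(M_y)$ satisfies $\int u\,d\mu_y=0$ and $\Delta_yu\geq-F$, where
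$F\geq0$, then
\begin{equation}\label{green}
\sup_{M_y}u\leq e^{CL(y)}\|F\|_{L^{2k}(\mu_y)}.
\end{equation}
\end{lemma}

\begin{proof}
Fix finite atlases of $M$ and $Z$. By \eqref{poly}, at each $x\in M_y$ some $m$
components of $f$ have a differential whose least singular value is at least
$e^{-CL(y)}$. Their second derivatives are bounded. By the implicit function
theorem, $M_y$ is near $x$ a graph of slope at most $1$ over a ball of radius
$e^{-CL(y)}$ in $T_xM_y$. So for some $r=e^{-C'L(y)}$, each intrinsic ball
$B(x,3r)$ lies in a patch $P_x\subset M_y$ that is uniformly bi-Lipschitz to a
Euclidean ball of radius $r$.

A maximal $r$-separated set $\{x_i\}$ has at most $Cr^{-2k}$ points, and the
balls $B(x_i,r)$ cover $M_y$. If two of these balls meet, the corresponding
patches overlap in volume at least $C^{-1}r^{2k}$. By the Euclidean Poincar\'e
inequality, the averages of $g$ on the two patches then differ by at most
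$Cr^{1-2k}\int_{M_y}|dg|$. Since $M_y$ is connected, we obtain \eqref{poinc} by
summing along chains of patches.

Let $d_y$ be the diameter of $\omega_{SF,y}$, attained at two points $x,x'$, and
let $g$ be the $\omega_{SF,y}$-distance from $x$. Then
$|dg|^2_{\omega_M}\leq C\tr_{\omega_M}\omega_{SF,y}$, and this trace has integral
$k$. So \eqref{poinc} and \eqref{dens} give
$\int|g-\bar g|\,d\mu_y\leq e^{CL(y)}$. By Bishop-Gromov, the balls of radius
$d_y/4$ about $x$ and $x'$ have $\mu_y$-measure at least $4^{-2k}$, and
$|g-\bar g|\geq d_y/4$ on one of them. Thus $d_y\leq e^{CL(y)}$.

By the heat kernel bounds of Li-Yau \cite{LY}, the Green function $\mathcal G$ of
$-\Delta_y$ with respect to the probability measure $\mu_y$ satisfies
$\mathcal G\geq-Cd_y^2$ and
$\|\mathcal G(x,\cdot)\|_{L^{2k/(2k-1)}}\leq Cd_y^2$, with $C$ depending only on
$k$. Now \eqref{green} follows from
$u(x)=\int(\mathcal G(x,\cdot)+Cd_y^2)(-\Delta_yu)\,d\mu_y$.
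\end{proof}

If $\phi$ is a smooth $\omega_M$-psh function on $M_y$, then
\begin{equation}\label{cln}
\int_{M_y}d\tau_{s,\lambda}\phi\wedge d^c\tau_{s,\lambda}\phi\wedge\omega_M^{k-1}
=-\int_{M_y}(\tau_{s,\lambda}\phi)\,dd^c\phi\wedge\omega_M^{k-1}\leq\lambda.
\end{equation}
The next lemma says that the values of $\phi$ cluster around boundedly many
numbers, however degenerate $M_y$ is.

\begin{lemma}\label{cluster}
There are $\alpha,C>0$ with the following property. For every $y\in N_0$ and
every smooth $\omega_M$-psh function $\phi$ on $M_y$, there is a set
$P\subset\mathbb{R}$ with at most $C$ elements such that
\[
\int_{M_y}e^{\alpha\dist(\phi,P)}\omega_M^k\leq C,\qquad
\sup_{M_y}\phi\leq\max P+C,
\]
and such that $\{|\phi-p|\leq C\}$ has $\omega_M^k$-measure at least $C^{-1}$ for
each $p\in P$.
\end{lemma}

\begin{proof}
The assertion becomes weaker as $\alpha$ decreases and $C$ increases. So it is
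enough to show that every sequence of smooth fibers has a subsequence along which
it holds with uniform constants. The fibers have equal volume. By Bishop's
theorem \cite{Bi}, a subsequence converges in the Hausdorff sense to an analytic
set $Y\subset M$ of pure dimension $k$.

Near each $x\in Y$ choose coordinates centered at $x$ such that $x$ is isolated
in the intersection of $Y$ with each coordinate $(n-k)$-plane. This can be
arranged by a generic linear change. For each of the $\binom nk$ coordinate
projections $\pi_I$ to $\mathbb{C}^k$, choose a small product of balls
$U_I\times U_I'$ about $x$ such that $Y$ misses
$\overline{U_I}\times\partial U_I'$. Finitely many of the neighborhoods
$\bigcap_I(\frac12U_I\times U_I')$ cover $Y$. Discarding finitely many terms, we
may assume that they cover each fiber $M_y$ in our subsequence, and that $M_y$
misses all the sets $\overline{U_I}\times\partial U_I'$. Then each map
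\[
\pi_I:M_y\cap(U_I\times U_I')\to U_I
\]
with nonempty source is a finite branched covering. Its degree $d$ is bounded in
terms of the volume of $M_y$.

Fix one of these coverings. For $z\in U_I$ let
$\phi_1(z)\geq\dots\geq\phi_d(z)$ be the values of $\phi$ over $z$, counted with
multiplicity. These functions are continuous, and locally Lipschitz off the
branch locus, which is removable for $W^{1,2}$. By \eqref{cln} we have
$\int_{U_I}|\nabla\tau_{s,\lambda}\phi_j|^2\leq C\lambda$. Lemma \ref{trunc}
gives numbers $p_j$ with
\begin{equation}\label{l1sheet}
\|\phi_j-p_j\|_{L^1(U_I)}\leq C.
\end{equation}
Let $\phi_1'\geq\dots\geq\phi_d'$ be the ordered values of the sum of $\phi$ and a
fixed bounded local potential of $\omega_M$. Then $|\phi_j'-\phi_j|\leq C$. The
function $S_j=\sum_{l\leq j}(\phi_l'-p_l)$ is continuous, and off the branch
locus it is locally a maximum of finitely many psh functions. So $S_j$ is psh on
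$U_I$, with bounded $L^1$ norm. By the sub-mean value inequality and the
exponential integrability of psh functions \cite[Theorem 4.4.5]{Ho}, on
$\frac12U_I$ we have $S_j\leq C$ and $\int e^{2\alpha|S_j|}\leq C$, for a uniform
$\alpha>0$. Taking differences of consecutive $S_j$, we get
\[
\sup_{\frac12U_I}\phi_1\leq p_1+C,\qquad
\int_{\frac12U_I}e^{\alpha|\phi_j-p_j|}\leq C.
\]

Let $P$ be the set of the numbers $p_j$ from all the coverings. On each
neighborhood in our cover, $\omega_M^k|_{M_y}$ is at most a constant times the
sum over $I$ of the pullbacks of Lebesgue measure by $\pi_I$. This gives the
first two assertions. The last one follows from \eqref{l1sheet} and Chebyshev's
inequality, since $\pi_I$ is uniformly Lipschitz.
\end{proof}

\begin{proposition}\label{skoda}
For all $y\in N_0$ and all $\omega_M$-psh functions $\phi$ on $M_y$ with
$\sup\phi=0$,
\begin{equation}\label{sk}
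\int_{M_y}e^{-\alpha\phi}(\omega_M^k+\mu_y)\leq e^{CL(y)},\qquad
\int_{M_y}|\phi|\,(\omega_M^k+\mu_y)\leq CL(y).
\end{equation}
Furthermore $|\xi|\leq CL$ on $M_0$.
\end{proposition}

\begin{proof}
By regularization we may assume that $\phi$ is smooth. Suppose that two
consecutive elements of $P$ are at distance $R$, and let $s$ be their midpoint.
If $R$ exceeds a uniform constant, Lemma \ref{cluster} shows that
$g=\tau_{s,1}\phi$ takes each of the values $0$ and $1$ on a set of measure at
least $C^{-1}$. It also shows that $\{s<\phi<s+1\}$ has measure at most
$Ce^{-\alpha R/2}$. By \eqref{poinc}, Cauchy-Schwarz and \eqref{cln},
\[
C^{-1}\leq\int_{M_y}|g-\bar g|\,\omega_M^k\leq e^{CL(y)}e^{-\alpha R/4}.
\]
So $R\leq CL(y)$. Since $P$ has boundedly many elements and $\max P\geq-C$, we
get $-\phi\leq\dist(\phi,P)+CL(y)$. Together with \eqref{dens}, this proves the
first inequality in \eqref{sk}. The second follows by Jensen's inequality.

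We now use the uniform version of Ko\l odziej's estimate in
\cite[Theorem A]{DGG}. Let $\theta$ be a K\"ahler form on a compact $k$-fold and
let $\mu'$ be a smooth probability volume form with
$\int e^{-\alpha(\phi-\sup\phi)}d\mu'\leq A$ for all $\theta$-psh $\phi$. The
theorem says that the solution of $(\theta+dd^c\phi)^k=(\int\theta^k)\mu'$ has
oscillation bounded in terms of $k,\alpha,A$ alone. By \eqref{sk} and H\"older's
inequality, it applies to $\theta=\omega_M|_{M_y}/L(y)$ and $\mu'=\mu_y$, with
$A=e^C$. So the oscillation of $\xi$ on $M_y$ is at most $CL(y)$. Since
$E(\xi)=0$, the function $\xi$ vanishes somewhere on $M_y$, and the last claim
follows.
\end{proof}

We turn to the base. It is well known that $\owp$ has Poincar\'e growth:
\begin{equation}\label{wp}
0\leq\owp\leq C\Big(\oh+\sum_i\ell_i^{-2}\,d\ell_i\wedge d^c\ell_i\Big).
\end{equation}
We recall the reason, which does not require projectivity. Take a finite \'etale
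cover of $M$ with trivial canonical bundle, pull it back by a holomorphic map
$\iota$ from the unit disc to $N_0$, and choose a connected component. The
primitive cohomology of the fibers in degree $k$ is a polarized real variation
of Hodge structure. The form $\iota^*\owp$ is the curvature of its $(k,0)$ part,
and so it is bounded by a fixed multiple of the pullback of the invariant metric
on the period domain. Horizontal holomorphic sectional curvatures of that domain
have a negative upper bound \cite[Theorem 9.1]{GS}. By the Ahlfors-Schwarz lemma,
$\iota^*\owp$ is at most a fixed multiple of the Poincar\'e metric. Applying this
to the coordinate discs in $\hat N\backslash\bigcup E_i$, and to the universal
covers of the punctured ones, gives \eqref{wp}. In particular, by \eqref{poly},
\begin{equation}\label{wpoly}
W\leq e^{CL}.
\end{equation}

\begin{lemma}\label{mass}
The functions $\tr_\omega\beta$, $\Delta L$ and $W$ lie in $L^1(N_0,\nu)$, and
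\begin{equation}\label{tail}
\int_{\{L\geq T\}}W\,d\nu\leq\frac CT\qquad\text{for all }T\geq1.
\end{equation}
There are functions $\zeta_R\in C_c^\infty(N_0)$, $0\leq\zeta_R\leq1$, which
equal $1$ on $\{L\leq R\}$ and satisfy $\int|\nabla\zeta_R|^2d\nu\to0$ as
$R\to\infty$.
\end{lemma}

\begin{proof}
The bounded function $\vp$ extends to an $\oh$-psh function on $\hat N$, and
$f^*\vp$ extends to an $\omega_0$-psh function on $M$. We use Bedford-Taylor
products, which do not charge proper analytic subsets. On $M$ this gives
$\int\tr_\omega\beta\,d\nu=a$.

Let $\Sigma$ be a smooth closed semipositive $(1,1)$-form on $\hat N$, and let
$F\geq0$ be such that $-F$ is $C\oh$-psh. We have the Chern-Levine-Nirenberg
inequality
\begin{equation}\label{cln2}
\int_{N_0}F\,\Sigma\wedge\omega^{m-1}
\leq\int_{\hat N}(F+C')\,\Sigma\wedge\oh^{m-1}.
\end{equation}
To see this, truncate $F$ from above, use $\omega\leq\oh+dd^c\vp$, and remove the
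terms $dd^c\vp$ one at a time. For the closed positive currents $Q$ that occur,
\[
\int F\,dd^c\vp\wedge Q=\int(\vp-\inf\vp)\,dd^cF\wedge Q\leq C'\int\oh\wedge Q,
\]
and the last integral is cohomological.

Taking $\Sigma=\oh$ and $F=L$, we get
\begin{equation}\label{mass1}
\int_{N_0}L\,\tr_\omega\oh\,d\nu\leq C,
\end{equation}
and in particular $\Delta L\in L^1$. Next, for $s\geq1$ and a fixed large $A$, the
smooth closed form $\Sigma=A\oh+dd^c\log(|\sigma_i|^2+e^{-s})$ satisfies
\[
\tfrac14e^{-|\ell_i-s|}d\ell_i\wedge d^c\ell_i\leq\Sigma
\leq C\oh+e^{-|\ell_i-s|}d\ell_i\wedge d^c\ell_i.
\]
Take $F=L-\ell_i\geq1$. In coordinates with $E_j=\{z_j=0\}$, the logarithmic
singularities of $F$ involve only the variables $z_j$ with $j\neq i$, and the
integral of $e^{-|\ell_i-s|}|z_i|^{-2}$ in the variable $z_i$ is bounded
independently of $s$. So \eqref{cln2} and Fubini's theorem give
\begin{equation}\label{mass2}
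\int_{\{s\leq\ell_i\leq s+1\}}(L-\ell_i)\,|\nabla\ell_i|^2\,d\nu\leq C.
\end{equation}
Therefore the integral of $\ell_i^{-2}|\nabla\ell_i|^2$ over
$\{s\leq\ell_i\leq s+1,\ L\geq T\}$ is always at most $Cs^{-2}$, and is at most
$Cs^{-2}/T$ if $s+1\leq T/2$. Summing over $s=1,2,\dots$ and using \eqref{wp} and
\eqref{mass1}, we obtain \eqref{tail}. The case $T=1$ says that $W\in L^1$.

Finally, let $\zeta_R=\zeta(L/R)$, where $\zeta$ is a cutoff equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$. By \eqref{mass2},
$\int|\nabla\zeta_R|^2d\nu\leq C/R$.
\end{proof}

\section{Estimates and the rate of smooth convergence}\label{sect3}

In this section we prove Theorem \ref{main1}. From now on $t$ is small, and
constants are independent of $t$ and $y$. Let
\[
\Gamma(x)=m(x^{-1/m}-1)+x-1,\qquad q_t(y)=\int_{M_y}\Gamma(\rho_t)\,d\mu_y.
\]
The function $\Gamma$ is convex on $(0,\infty)$, with $\Gamma(1)=\Gamma'(1)=0$ and
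$\Gamma''\geq1$ on $(0,1]$. Hence $\Gamma(x)\geq\frac12(1-x)_+^2$.

\begin{lemma}\label{key}
On $N_0$ we have
\[
\Delta v_t\geq\tfrac12q_t-t\tr_\omega\beta
-tW\min\big(CL,\ e^{CL}t^{\frac1{2k}}\big).
\]
\end{lemma}

\begin{proof}
We compute $f_*(\ot\wedge\osf^k)$ in two ways. Since $f_*(\osf^{k+1})=0$ and
$f_*(u_t\osf^k)=0$, equation \eqref{decomp} shows that it equals
$\omega+t\gamma_t$. On the other hand $\osf$ has no mixed block, so the part of
$\ot\wedge\osf^k$ of top vertical degree is
\[
\big[(\ot)_{hh}+t(k+\Delta_yu_t)(\osf)_{hh}\big]\wedge(\osf)_{vv}^k.
\]
Taking traces and using \eqref{amgm} and \eqref{beq}, we find
\[
\begin{split}
m+t\tr_\omega\beta+\Delta v_t
&=\int_{M_y}\tr_\omega(\ot)_{hh}\,d\mu_y+t\int_{M_y}u_t\,\Delta_yb\,d\mu_y\\
&\geq m\int_{M_y}\rho_t^{-1/m}d\mu_y-t\int_{M_y}u_t\kappa\,d\mu_y.
\end{split}
\]
As $\int\rho_t\,d\mu_y=1$, this gives
\begin{equation}\label{key1}
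\Delta v_t\geq q_t-t\tr_\omega\beta-tW\sup_{M_y}u_t.
\end{equation}

The function $\xi+u_t$ is $\omega_M$-psh on $M_y$ and $u_t$ has average zero, so
Proposition \ref{skoda} gives
\begin{equation}\label{sup1}
\sup_{M_y}u_t\leq CL(y).
\end{equation}
We also have $\Delta_yu_t\geq k(\rho_t^{1/k}-1)\geq-k(1-\rho_t)_+$, so by
\eqref{green}
\begin{equation}\label{sup2}
\sup_{M_y}u_t\leq e^{CL}\|(1-\rho_t)_+\|_{L^{2k}(\mu_y)}
\leq e^{CL}(2q_t)^{\frac1{2k}}.
\end{equation}
At a point where $q_t\geq2tW\sup_{M_y}u_t$, the lemma follows at once from
\eqref{key1}. At any other point, \eqref{sup1} and \eqref{wpoly} give
$q_t\leq te^{CL}$, and the lemma follows from \eqref{key1}, \eqref{sup1} and
\eqref{sup2}.
\end{proof}

\begin{lemma}\label{parts}
Let $V$ be a bounded, locally Lipschitz function on $N_0$. Suppose that
$\Delta V\geq g-F$ weakly, where $g,F\geq0$, $g\in L^1_{\rm loc}$ and
$F\in L^1(\nu)$. Then $\nabla V\in L^2(\nu)$, and for all $s,\lambda$
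\[
\int g\,d\nu\leq\int F\,d\nu,\qquad
\int|\nabla\tau_{s,\lambda}V|^2d\nu\leq\lambda\int F\,d\nu.
\]
\end{lemma}

\begin{proof}
Testing against $\zeta_R^2(V-\inf V)$ and using Cauchy-Schwarz bounds
$\int\zeta_R^2|\nabla V|^2d\nu$ independently of $R$. So $\nabla V\in L^2$, and
hence $\int|\nabla V||\nabla\zeta_R|\,d\nu\to0$. Now test against $\zeta_R$ and
against $\zeta_R\tau_{s,\lambda}V$, and let $R\to\infty$.
\end{proof}

We cannot apply this directly to $v_t$, because we have not shown that $v_t$ is
bounded or that $WL$ is integrable. Very close to $D$ we therefore replace $v_t$
by another fiber average.

\begin{proposition}\label{l1}
For every coordinate ball $B\Subset N_0$ there are constants $\bar v_t$ such that
$\|v_t-\bar v_t\|_{L^1(B)}\leq C_Bt$. Moreover
\begin{equation}\label{qbound}
\int_{N_0}\min(1,q_t)\,d\nu\leq Ct.
\end{equation}
\end{proposition}

\begin{proof}
Let $v_t'=f_*(\psi_t\,\omega_M^k)$. This function is bounded by \eqref{global}.
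Since
\[
\omega+(k+1)t\beta+dd^cv_t'=f_*(\ot\wedge\omega_M^k)\geq0,
\]
we have $\Delta v_t'\geq-F_2$, where $F_2=m+(k+1)t\tr_\omega\beta$. The function
$\psi_t/t$ is $\omega_M$-psh on each fiber, and
$v_t=\int_{M_y}(\psi_t-t\xi)\,d\mu_y$. So Proposition \ref{skoda} gives a constant
$C_0$ with
\begin{equation}\label{compare}
|v_t-v_t'|\leq C_0tL.
\end{equation}
By Lemma \ref{key}, $\Delta(v_t-2C_0tL)\geq\frac12q_t-F_1$, where
\[
F_1=t\tr_\omega\beta+2C_0t|\Delta L|+tW\min\big(CL,\ e^{CL}t^{\frac1{2k}}\big).
\]

Put $T=A|\log t|$, with $A$ so large that $\nu(\{L\geq T\})\leq Ct$. This is
possible by \eqref{poly}. Define
\[
V=\max\big(v_t-2C_0tL,\ v_t'-3C_0tT\big).
\]
By \eqref{compare}, $V$ is bounded, the first entry is the larger one on
$\{L<T\}$, and the second is the larger one on $\{L>3T\}$. Kato's inequality for
the maximum of two smooth functions gives
\[
\Delta V\geq\tfrac12q_t\mathbf 1_{\{L<T\}}-F,\qquad
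F=F_1\mathbf 1_{\{L\leq3T\}}+F_2\mathbf 1_{\{L\geq T\}}.
\]

We claim that $\int F\,d\nu\leq Ct$. By Lemma \ref{mass} and the choice of $T$,
only the last term of $F_1$ needs attention. Fix $\ve>0$ so small that
$e^{CL}t^{1/(2k)}\leq1$ wherever $L\leq\ve|\log t|$. Then by \eqref{tail}
\[
\int_{\{L\leq3T\}}W\min\big(CL,e^{CL}t^{\frac1{2k}}\big)\,d\nu
\leq\int_{N_0}W\,d\nu+3CT\int_{\{L\geq\ve|\log t|\}}W\,d\nu
\leq C+\frac{CA}{\ve},
\]
which proves the claim.

Lemma \ref{parts} now gives $\int_{\{L<T\}}q_t\,d\nu\leq Ct$, and hence
\eqref{qbound}. It also gives
$\int|\nabla\tau_{s,\lambda}V|^2d\nu\leq Ct\lambda$. For small $t$ we have
$V=v_t-2C_0tL$ on $B$, so the first assertion follows from Lemma \ref{trunc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We work over a coordinate ball $B\Subset N_0$. We say that a family of tensors is
$O(t^\theta)$ if it is bounded in $C^\infty_{\rm loc}$ after division by
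$t^\theta$, and that it is $O(t^{\theta-})$ if it is $O(t^{\theta-\ve})$ for every
$\ve>0$. By interpolation, a family that is $O(t^{\theta'})$ for some
$\theta'\in\mathbb{R}$, and has $L^1$ norm at most $Ct^\theta$ on compact sets, is
$O(t^{\theta-})$.

By \eqref{smooth} and \eqref{psi}, we have $v_t=O(1)$ and $u_t=O(t^{-1})$. Since
$u_t$ has average zero, $\|u_t\|_{L^1(\mu_y)}\leq2\sup_{M_y}u_t$. So Proposition
\ref{l1}, \eqref{sup1} and interpolation give
\[
v_t-\bar v_t=O(t^{1-}),\qquad t\gamma_t=O(t^{1-}),\qquad u_t=O(t^{0-}).
\]
By \eqref{c2} the metrics $G_t$ have a uniform positive lower bound, so
$G_t^{-1}=O(t^{0-})$. Then \eqref{schur} gives $H_t=\omega+O(t^{1-})$, and
\eqref{det} gives $\rho_t=1+O(t^{1-})$. Inserting this in the first inequality of
\eqref{sup2} and interpolating again, we get $u_t=O(t^{1-})$.

With this improvement we have
\[
{\det}_\omega H_t=1+t\tr_\omega\gamma_t+tb+O(t^{2-}),\qquad
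\rho_t=1+\Delta_yu_t+O(t^{2-}),
\]
and \eqref{det} becomes
\[
t\tr_\omega\gamma_t+tb+\Delta_yu_t=at+O(t^{2-}).
\]
We separate this equation into its fiber average and the remainder:
\begin{equation}\label{final}
\Delta v_t=t(a-\tr_\omega\beta)+O(t^{2-}),\qquad \Delta_yu_t=-tb+O(t^{2-}).
\end{equation}
The first equation shows that $\tr_\omega\gamma_t\to a$. Together with
Proposition \ref{l1} and interior estimates for the fixed operator $\Delta$, it
gives $v_t-\bar v_t=O(t)$, so $\gamma_t=O(1)$. The Green operators of the smooth
family $\Delta_y$ preserve $C^\infty_{\rm loc}$ bounds, so the second equation
gives $u_t=O(t)$.

The remaining upper bounds follow from \eqref{decomp}. The lower bound in
\eqref{rate} follows by restricting \eqref{c2} to vertical vectors.
\end{proof}

\section{The first order term}\label{sect4}

In this section we prove Theorem \ref{main2}. By \eqref{final}, any subsequential
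limit $w$ of $v_t/t$, taken modulo constants, solves $\Delta w=a-\tr_\omega\beta$
on $N_0$. The point is to exclude a source term supported on $D$.

We use the functions $w_t=tE(\psi_t/t)$. They satisfy $|w_t|\leq\sup|\psi_t|$,
because $\psi_t/t$ is $\omega_M$-psh on the fibers. By Theorem \ref{main1},
\begin{equation}\label{wv}
w_t-v_t=tE(\xi+u_t)=O(t^2)\quad\text{in }C^\infty_{\rm loc}(N_0).
\end{equation}
Write $\chi=f^*\omega$, $\theta=t\omega_M$ and
$\eta=\ot-\chi=\theta+dd^c\psi_t$. By \eqref{energy},
\begin{equation}\label{push}
f_*(\eta^k)=t^k,\qquad f_*(\eta^{k+1})=(k+1)t^k(t\beta+dd^cw_t).
\end{equation}

\begin{lemma}\label{bounded}
We have $\nabla w_t\in L^2(\nu)$ and $\int|\Delta w_t|\,d\nu\leq Ct$.
\end{lemma}

\begin{proof}
We compute $f_*(\ot^{k+1})$ first from \eqref{push}, and then from the
$\ot$-orthogonal splitting of $TM_0$. The result is
\[
\omega+t\beta+dd^cw_t=\int_{M_y}H_t\,\rho_t\,d\mu_y.
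\]
By \eqref{amgm}, it follows that
$\Delta w_t+t\tr_\omega\beta\geq-m\int_{M_y}(1-\rho_t^{1-1/m})\,d\mu_y$. For $x>0$
we have
\[
m(1-x^{1-1/m})+(m-1)(x-1)\leq C\,\Gamma(x),
\]
since the left hand side is bounded near $0$, vanishes to second order at $1$ and
grows at most linearly. Hence $\Delta w_t\geq-t\tr_\omega\beta-\min(m,Cq_t)$. By
\eqref{qbound}, the negative part of $\Delta w_t$ has integral at most $Ct$. We
conclude by Lemma \ref{parts}, with $g$ and $F$ the positive and negative parts
of $\Delta w_t$.
\end{proof}

The current $\chi$ has bounded potentials on $M$. So we may integrate by parts on
$M$ in the sense of Bedford-Taylor, and none of the measures below charges
$M\backslash M_0$. Consider the positive measure
\[
\mathcal E_t=d\psi_t\wedge d^c\psi_t\wedge
\sum_{i=0}^{n-1}\ot^i\wedge(\chi+\theta)^{n-1-i}.
\]

\begin{lemma}\label{tight}
For every $\ve>0$ there is a compact set $K\subset N_0$ such that
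$\mathcal E_t(M\backslash f^{-1}(K))\leq\ve t^{k+1}$ for all small $t$.
\end{lemma}

\begin{proof}
Let $I(y)=\int_{M_y}\xi\,(\omega_M^k-\mu_y)$. The functions $\psi_t$ are
uniformly bounded and tend to zero on $M_0$. Using \eqref{ma}, \eqref{fubini} and
dominated convergence, we get
\[
\begin{split}
t^{-k-1}\mathcal E_t(M)&=t^{-k-1}\int_M\psi_t\big((\chi+\theta)^n-\ot^n\big)\\
&=\binom nm\int_{N_0}\Big(\int_{M_y}\frac{\psi_t}{t}\,(\omega_M^k-\mu_y)\Big)
d\nu+o(1).
\end{split}
\]
The inner integral tends to $I(y)$ by Theorem \ref{main1}. By Proposition
\ref{skoda} it is bounded in absolute value by $CL$, which is integrable. So
$t^{-k-1}\mathcal E_t(M)\to\binom nm\int_{N_0}I\,d\nu$.

Over a compact set $K\subset N_0$, the forms $d\psi_t/t$ and $\eta/t$ are bounded,
by the proof of Theorem \ref{main1}. Their restrictions to the fibers converge to
$d\xi$ and $\omega_{SF,y}$. When we expand $t^{-k-1}\mathcal E_t$ in powers of
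$\chi$, only the terms containing $\chi^m$ survive in the limit. Thus over $K$
\[
t^{-k-1}\mathcal E_t\to\binom nm\chi^m\wedge d\xi\wedge d^c\xi\wedge
\sum_{i=0}^{k-1}\osf^i\wedge\omega_M^{k-1-i}.
\]
Integrating by parts on the fibers, we see that the limit has mass
$\binom nm\int_KI\,d\nu$. Since $I\in L^1(\nu)$, it suffices to take $K$ large.
\end{proof}

\begin{lemma}\label{limit}
For every $h\in C^0(N)$ we have
\[
\lim_{t\to0}\frac1t\int_{N_0}h\,\Delta w_t\,d\nu
=\int_{N_0}h\,(a-\tr_\omega\beta)\,d\nu.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{bounded}, we may assume that $h$ is the restriction of a smooth
function on $Z$. Then $-C\chi\leq dd^ch\leq C\chi$ on $M_0$. Expand
$\ot^n=(\chi+\eta)^n$ and use \eqref{ma} and \eqref{push}. This gives
\[
\binom nm t^k\int_{N_0}h\,(c_t-1-t\tr_\omega\beta-\Delta w_t)\,d\nu
=\sum_{l=k+2}^{n}\binom nl\int_Mh\,\eta^l\wedge\chi^{n-l}.
\]
We must show that each integral on the right is $o(t^{k+1})$. Write
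\[
\eta^l=\theta^l+l\,\theta^{l-1}\wedge dd^c\psi_t+(dd^c\psi_t)^2\wedge Q,
\]
where $Q$ is a homogeneous polynomial of degree $l-2$ in $\theta$ and $\eta$, with
universal coefficients. After integration by parts,
\[
\begin{split}
\int_Mh\,\eta^l\wedge\chi^{n-l}={}&t^l\int_Mh\,\omega_M^l\wedge\chi^{n-l}
+l\,t^{l-1}\int_M\psi_t\,dd^ch\wedge\omega_M^{l-1}\wedge\chi^{n-l}\\
&-\int_Md\psi_t\wedge d^c\psi_t\wedge dd^ch\wedge Q\wedge\chi^{n-l}.
\end{split}
\]
The first term is $O(t^{k+2})$, and the second is $o(t^{k+1})$ by dominated
convergence. The integrand of the third is $O(t^l)$ on compact subsets of $M_0$.
Substituting $\eta=\ot-\chi$ in $Q$, we see that it is also bounded in absolute
value by $C\mathcal E_t$ on all of $M_0$. By Lemma \ref{tight}, the third term is
$o(t^{k+1})$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $h\in C^0(N)\cap C^\infty(N_0)$ be such that $\Delta h$ has compact support in
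$N_0$. By Lemma \ref{parts}, $\nabla h\in L^2(\nu)$. Using Lemma \ref{bounded} and
the cutoffs $\zeta_R$, we may integrate by parts to get $\int\Delta h\,d\nu=0$ and
$\int w_t\Delta h\,d\nu=\int h\Delta w_t\,d\nu$. So \eqref{wv} and Lemma
\ref{limit} give
\begin{equation}\label{dual}
\lim_{t\to0}\int_{N_0}\frac{v_t}{t}\,\Delta h\,d\nu
=\int_{N_0}h\,(a-\tr_\omega\beta)\,d\nu.
\end{equation}

We claim that every $g\in C_c^\infty(N_0)$ with $\int g\,d\nu=0$ equals $\Delta h$
for such an $h$. Since $\int_Mf^*g\,d\mu=0$, we can solve
$\tr_{\ot}dd^ch_t=f^*g$ on $M$, with $h_t$ vanishing at a fixed point. The metrics
$\ot$ are Ricci--flat with bounded diameter, so the gradient estimate for the
Poisson equation gives $|h_t|+|dh_t|_{\ot}\leq C$. By \eqref{c2}, a subsequence of
$h_t$ converges locally uniformly on $M_0$. Since $\ot\to f^*\omega$, the limit is
of the form $f^*h$, where $h$ is Lipschitz for the length metric of
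$(N_0,\omega)$. By (H), $h$ extends continuously to $N$. For
$\zeta\in C_c^\infty(N_0)$ we have
$\tr_{\ot}dd^cf^*\zeta=\tr_{H_t}dd^c\zeta\to\Delta\zeta$ uniformly. Passing to the
limit in
\[
\int_Mh_t\,\tr_{\ot}(dd^cf^*\zeta)\,d\mu=\int_{N_0}g\zeta\,d\nu,
\]
we see that $\Delta h=g$ weakly on $N_0$. So $h$ is smooth there, and the claim is
proved.

The proof of Theorem \ref{main1} shows that $dv_t/t$ is bounded in
$C^\infty_{\rm loc}(N_0)$. As $N_0$ is connected, the family $v_t/t$ is precompact
in $C^\infty_{\rm loc}(N_0)$ modulo constants. By \eqref{dual}, every subsequential
limit $w$ satisfies \eqref{weak}, and by the claim \eqref{weak} determines $w$ up
to a constant. Therefore $\gamma_t\to\gamma=\beta+dd^cw$ in
$C^\infty_{\rm loc}(N_0)$. The theorem now follows from \eqref{decomp} and Theorem
\ref{main1}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bi} E. Bishop, {\em Conditions for the analyticity of certain sets},
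Michigan Math. J. {\bf 11} (1964), 289--304.
\bibitem{BG} L. Boccardo, T. Gallou\"et, {\em Non-linear elliptic and parabolic
equations involving measure data}, J. Funct. Anal. {\bf 87} (1989), 149--169.
\bibitem{BCS} M. Braun, Y.-J. Choi, G. Schumacher, {\em K\"ahler forms for
families of Calabi-Yau manifolds}, Publ. Res. Inst. Math. Sci. {\bf 56} (2020);
arXiv:1702.07886.
\bibitem{Ca} J. Cao, {\em Asymptotics of small eigenvalues on degenerations of
K\"ahler manifolds}, arXiv:2605.08023.
\bibitem{CVZ} G. Chen, J. Viaclovsky, R. Zhang, {\em Collapsing Ricci-flat metrics
on elliptic $K3$ surfaces}, arXiv:1910.11321.
\bibitem{DJZ} V. Datar, A. Jacob, Y. Zhang, {\em Adiabatic limits of
anti-self-dual connections on collapsed $K3$ surfaces}, arXiv:1809.08583.
\bibitem{DP} J.-P. Demailly, N. Pali, {\em Degenerate complex Monge-Amp\`ere
equations over compact K\"ahler manifolds}, Internat. J. Math. {\bf 21} (2010),
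357--405.
\bibitem{DGG} E. Di Nezza, V. Guedj, H. Guenancia, {\em Families of singular
K\"ahler-Einstein metrics}, J. Eur. Math. Soc. {\bf 25} (2023); arXiv:2003.08178.
\bibitem{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi, {\em A priori
$L^\infty$-estimates for degenerate complex Monge-Amp\`ere equations}, Int. Math.
Res. Not. {\bf 2008}, Art. ID rnn 070.
\bibitem{Fi} J. Fine, {\em Fibrations with constant scalar curvature K\"ahler
metrics and the CM-line bundle}, Math. Res. Lett. {\bf 14} (2007), 239--247.
\bibitem{GMN} D. Gaiotto, G. Moore, A. Neitzke, {\em Four-dimensional
wall-crossing via three-dimensional field theory}, Comm. Math. Phys. {\bf 299}
(2010), 163--224.
\bibitem{GS} P. Griffiths, W. Schmid, {\em Locally homogeneous complex manifolds},
Acta Math. {\bf 123} (1969), 253--302.
\bibitem{GHJ} M. Gross, D. Huybrechts, D. Joyce, {\em Calabi-Yau manifolds and
related geometries}, Springer, 2003.
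\bibitem{GTZ} M. Gross, V. Tosatti, Y. Zhang, {\em Collapsing of abelian fibered
Calabi-Yau manifolds}, Duke Math. J. {\bf 162} (2013), 517--551.
\bibitem{GW} M. Gross, P.M.H. Wilson, {\em Large complex structure limits of $K3$
surfaces}, J. Differential Geom. {\bf 55} (2000), 475--546.
\bibitem{HT1} H.-J. Hein, V. Tosatti, {\em Remarks on the collapsing of torus
fibered Calabi-Yau manifolds}, arXiv:1402.0610.
\bibitem{HT} H.-J. Hein, V. Tosatti, {\em Smooth asymptotics for collapsing
Calabi-Yau metrics}, Comm. Pure Appl. Math. {\bf 78} (2025); arXiv:2102.03978.
\bibitem{Ho} L. H\"ormander, {\em An introduction to complex analysis in several
variables}, third edition, North-Holland, 1990.
\bibitem{LY} P. Li, S.-T. Yau, {\em On the parabolic kernel of the Schr\"odinger
operator}, Acta Math. {\bf 156} (1986), 153--201.
\bibitem{Li1} Y. Li, {\em A gluing construction of collapsing Calabi-Yau metrics
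on $K3$ fibred 3-folds}, Geom. Funct. Anal. {\bf 29} (2019), 1002--1047.
\bibitem{Li2} Y. Li, {\em Uniform Skoda integrability and Calabi-Yau
degeneration}, arXiv:2006.16961.
\bibitem{STZ} J. Song, G. Tian, Z. Zhang, {\em Collapsing behavior of Ricci-flat
K\"ahler metrics and long time solutions of the K\"ahler-Ricci flow},
arXiv:1904.08345.
\bibitem{Sz} G. Sz\'ekelyhidi, {\em Gromov-Hausdorff limits of collapsing
Calabi-Yau fibrations}, arXiv:2505.14939.
\bibitem{To} V. Tosatti, {\em Limits of Calabi-Yau metrics when the K\"ahler class
degenerates}, J. Eur. Math. Soc. {\bf 11} (2009), 755--776.
\bibitem{To1} V. Tosatti, {\em Adiabatic limits of Ricci-flat K\"ahler metrics},
J. Differential Geom. {\bf 84} (2010), 427--453.
\bibitem{To2} V. Tosatti, {\em Ricci-flat metrics on Calabi-Yau manifolds},
Proceedings of the ICM 2026; arXiv:2509.25607.
\bibitem{TWY} V. Tosatti, B. Weinkove, X. Yang, {\em The K\"ahler-Ricci flow,
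Ricci-flat metrics and collapsing limits}, arXiv:1408.0161.
\bibitem{Ya} S.-T. Yau, {\em On the Ricci curvature of a compact K\"ahler manifold
and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31}
(1978), 339--411.
\bibitem{Zh} Y. Zhang, {\em Convergence of K\"ahler manifolds and calibrated
fibrations}, PhD thesis, Nankai Institute of Mathematics, 2006.
\end{thebibliography}
\end{document}
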